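\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Energy identity for wave maps]{Energy identity for wave maps to general targets below the two-bubble threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a wave map of bounded energy from a light cone in $\R^{1+2}$ to a general closed manifold $N$, and let $E_0$ be the least energy of a harmonic sphere in $N$. Along suitable times tending to the blow-up time or to infinity, the energy strictly inside the cone concentrates at finitely many velocities. We prove the energy identity at every concentration point whose rest energy is less than $2E_0$: the map converges there strongly to one travelling harmonic sphere, and no energy is left in the neck. No symmetry of $\phi$ or $N$ is assumed, and the sphere may be branched, unstable or degenerate. Points with enough energy for two bubbles are not treated.
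\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a smooth closed Riemannian manifold, isometrically embedded in $\R^k$, with second fundamental form $A$ and tangential projection $P(y)$. For a map $\phi(t,x)$ from a domain of $\R^{1+2}$ to $N$, we write $\partial\phi=(\phi_t,\nabla\phi)$ and
\[
e(\phi)=\tfrac12|\partial\phi|^2,\qquad E(\phi(t),\Omega)=\int_\Omega e(\phi)(t,x)\,dx .
\]
The map is a wave map if
\begin{equation}\label{eq:wm}
\Box\phi=F(\phi):=A(\phi)(\partial^a\phi,\partial_a\phi),\qquad \Box=\Delta-\partial_t^2 .
\end{equation}
Thus each time slice is an approximate harmonic map, with tension field $P(\phi)\phi_{tt}$.

A harmonic sphere is a nonconstant harmonic map $\omega:\R^2\to N$ of finite energy. Let $\Sigma$ be the set of their energies and $E_0=\inf\Sigma$, which is positive \cite{SU}. For $|c|<1$, let $B_c$ be the Lorentz boost of velocity $c$ and $\Gamma_c=(1-|c|^2)^{-1/2}$. Then $\omega_c=\omega\circ B_c^{-1}$ is a travelling wave map of energy $\Gamma_cE(\omega)$.

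The energy identity asserts that the energy lost by concentration is that of the harmonic spheres which bubble off. In the elliptic theory it is now well understood; see \cite{Parker,Qing,DT,QT} for harmonic maps from surfaces and for tension fields bounded in $L^2$. For tension fields bounded in $L^p$, $p>1$, it was proved by Lin and Wang \cite{LW} for round spheres and by Wang, Wei and Zhang \cite{WWZ} for general targets. For stationary harmonic maps in higher dimensions, the corresponding two steps are due to Lin and Rivi\`ere \cite{LR} and to Naber and Valtorta \cite{NV}.

For wave maps no such bound on the tension field is available. Sterbenz and Tataru \cite{ST1,ST2} proved, for every closed target, that a solution which blows up or fails to scatter bubbles off a travelling harmonic sphere. The equivariant case goes back to Struwe \cite{Struwe}. Whether the bubbles account for the concentrated energy is the first step of the soliton resolution conjecture.
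\medskip

{\bf Q: does the energy identity hold inside the light cone for wave maps to a general target?}
\medskip

For equivariant maps to $\mathbb S^2$ the whole conjecture is known \cite{Cote,JK,DKMM,JL}. Without symmetry, Grinis \cite{Grinis} answered {\bf Q} for round spheres at arbitrary energy, using their conservation laws. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} described the blow-up for the round $\mathbb S^2$ at energies close to $E_0$. For general targets, solutions concentrating one harmonic sphere have been constructed by Colbrook \cite{Col}, and the bubble need not be unique \cite{EM}, but we know of no energy identity.

The difficulty is the following. A neck is close to a geodesic traversed with a small speed $v$ in the variable $\log|x|$, so its energy is about $v^2$ times its logarithmic length. In the elliptic theory $v$ is controlled by the Hopf differential. For a wave map, the same computation only says that $v^2$ is proportional to the mean kinetic energy of the bubble. Hence a slowly vibrating bubble could hold open a neck of length $v^{-2}$ and of positive energy. We exclude this for a single bubble, by showing that such a vibration would have to radiate.

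Write $D(x,r)$ for a disk in $\R^2$ and $D_r=D(0,r)$. Let $\phi$ be a smooth wave map in the cone $|x|\le t$, either for $0<t\le1$ or for $t\ge1$, with $E(\phi(t),D_t)$ bounded. Put $X=\partial_t+t^{-1}x\cdot\nabla$. We consider times $t_n\to0$, respectively $t_n\to\infty$, such that
\begin{equation}\label{eq:good}
\sup_{0<r\le t_n/2}\ \frac1r\int_{t_n-r}^{t_n+r}\int_{D_t}|X\phi|^2\,dx\,dt\to0 .
\end{equation}
We prove the following theorem.

\begin{Theorem}\label{thm:main}
Sequences satisfying \eqref{eq:good} exist. Each of them has a subsequence along which, weakly in the open unit disk,
\[
t_n^2\,e(\phi)(t_n,t_nx)\,dx\rightharpoonup\sum_{i=1}^{k_0}\Gamma_{c_i}m_i\,\delta_{c_i},
\]
where $k_0\ge0$, the $c_i$ are distinct and $m_i\ge E_0$. For every $i$ with $m_i<2E_0$ there are a harmonic sphere $\omega^i$, points $x_n^i$ and radii $r_n^i$ with the following properties.
\begin{itemize}
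\item[1.] $x_n^i/t_n\to c_i$ and $r_n^i/t_n\to0$.
\item[2.] {\bf Energy identity:} $m_i=E(\omega^i)$.
\item[3.] {\bf Strong convergence:} for all small $\rho>0$,
\[
\int_{D(t_nc_i,\,t_n\rho)}\Big|\partial\phi(t_n,x)-\frac1{r_n^i}(\partial\omega^i_{c_i})\Big(0,\frac{x-x_n^i}{r_n^i}\Big)\Big|^2dx\to0 .
\]
\end{itemize}
\end{Theorem}

The total energy and the number $k_0$ are unrestricted. If the energy in the cone is less than $2E_0$, then $k_0\le1$ and {\bf Q} has a positive answer. The theorem is deduced from a local statement.

\begin{Theorem}\label{thm:local}
Let $\phi_n:(-1,1)\times D_1\to N$ be smooth wave maps such that $e(\phi_n)\,dx\,dt\rightharpoonup m\,dt\otimes\delta_0$, where $0<m<2E_0$. Then $m\in\Sigma$.
\end{Theorem}

These results do not settle {\bf Q} at points with $m_i\ge2E_0$, and they say nothing about energy concentrating on the boundary of the cone.

\section{Bubble structure of almost static wave maps}

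We pass to subsequences without comment. The stress-energy tensor
\[
T_{ab}=\partial_a\phi\cdot\partial_b\phi-\tfrac12g_{ab}(|\nabla\phi|^2-|\phi_t|^2),\qquad g=\mathrm{diag}(-1,1,1),
\]
is divergence free, and $T_{00}=e(\phi)$, $T_{11}+T_{22}=|\phi_t|^2$. Hence
\[
E(\phi(t),D(x,r))\le E(\phi(t'),D(x,r+|t-t'|)),
\]
and for a sequence of bounded energy the measures $e(\phi_n(t))dx$ are weakly equicontinuous in $t$. For a radial nonincreasing cutoff $\chi$ we have the virial identity
\begin{equation}\label{eq:virial}
\frac d{dt}\int\chi\,\phi_t\cdot(x\cdot\nabla\phi)\,dx=-\int\chi|\phi_t|^2dx+\int|x\cdot\nabla\chi|\,T_{rr}\,dx ,
\end{equation}
where $T_{rr}=e(\phi)-|x|^{-2}|\phi_\theta|^2$. We also note that
\begin{equation}\label{eq:line}
\begin{gathered}
\text{a divergence free symmetric tensor measure carried by $\{x=0\}$}\\
\text{has only the component $T_{00}$, which is a multiple of $dt\otimes\delta_0$.}
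\end{gathered}
\end{equation}
To see this, test the divergence with $x_j\zeta(t)$.

We begin with a consequence of the small energy theory \cite{Tao,Tataru}.

\begin{Lemma}\label{lem:null}
There is $\epsilon_0>0$ such that, if $\sup_IE(\phi(t),\Omega)\le\epsilon_0$ and $\zeta\in C_c^\infty(I\times\Omega)$, then for all components $\phi^J,\phi^{J'}$ of the wave map $\phi$,
\[
\|\zeta\,\partial^a\phi^J\partial_a\phi^{J'}\|_{L^2_tH^{-3/4}_x}\le C_\zeta .
\]
\end{Lemma}

\begin{proof}
Localize to a small disk, and extend the data from a circle of small oscillation so that they have small energy and are constant near infinity. By finite speed of propagation we may then assume that $\phi$ is global. By \cite[Theorem 1.1 and Section 2]{ST1}, $\phi$ is bounded in a space $S$ whose Littlewood--Paley pieces satisfy, for some $\delta>0$,
\[
\|P_l(\partial^af_{l_1}\partial_af'_{l_2})\|_{L^2_{t,x}}\le C2^{\frac12\min(l_1,l_2)}2^{-(\frac12+\delta)(\max(l_1,l_2)-l)}\|f_{l_1}\|_S\|f'_{l_2}\|_S .
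\]
Summing over $l_1,l_2$ gives $\|P_l(\partial^a\phi^J\partial_a\phi^{J'})\|_{L^2_{t,x}}\le C2^{l/2}$, and the lemma follows.
\end{proof}

Put $\tn z_{I\times\Omega}=\sup_I(\|z\|_{H^1(\Omega)}+\|z_t\|_{L^2(\Omega)})$. Harmonic maps are regarded as static wave maps, and $F'(u)$ is the linearization of $F$ at $u$. We record loss of compactness by a defect measure, in the spirit of \cite{Gerard}.

\begin{Lemma}\label{lem:lin}
Let $\phi_n$ be wave maps on $I\times\Omega$, let $u_n\to u$ be smoothly convergent harmonic maps on $\Omega$, and let $\epsilon_n\to0$. Suppose that $w_n=(\phi_n-u_n)/\epsilon_n$ is bounded in $\tn\cdot$. Then $w_n\rightharpoonup w$ in $H^1_{loc}$ and $\partial_aw_n\cdot\partial_bw_n\rightharpoonup\partial_aw\cdot\partial_bw+\nu_{ab}$, where
\begin{equation}\label{eq:lin}
\Box w=F'(u)w,\qquad \nu\ge0,\qquad \nu_{00}=\nu_{11}+\nu_{22},\qquad \partial^a\nu_{ab}=0 .
\end{equation}
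\end{Lemma}

\begin{proof}
The statement is local, so Lemma \ref{lem:null} applies. Let $z_n=\phi_n-u_n$ and let $q_n$ be one of the products $\partial^az_n^J\partial_az_n^{J'}$. Locally, $q_n$ is $O(\epsilon_n^2)$ in $L^1$ and bounded in $L^2_tH^{-3/4}_x$. Let $G_n$ be supported in a fixed compact set, with $\|G_n\|_{L^\infty_tH^1_x}\le C\epsilon_n$. Then $\|P_{\le l}G_n\|_{L^\infty}\le C\sqrt l\,\epsilon_n$ and $\|P_{>l}G_n\|_{L^\infty_tH^{3/4}_x}\le C2^{-l/4}\epsilon_n$. Taking $2^l\approx\epsilon_n^{-8}$ gives
\begin{equation}\label{eq:quad}
\Big|\int G_nq_n\Big|\le C\epsilon_n^3|\log\epsilon_n|^{1/2}=o(\epsilon_n^2).
\end{equation}
Expanding $F$, we find
\begin{equation}\label{eq:expand}
\Box w_n=f_n+\epsilon_n^{-1}A(\phi_n)(\partial^az_n,\partial_az_n),
\end{equation}
where $f_n\rightharpoonup F'(u)w$ in $L^2_{loc}$ and the last term tends to zero in $L^1_{loc}$. This gives the equation for $w$. Note that $w_n\to w$ strongly in $L^2_{loc}$.

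Multiply \eqref{eq:expand} by $\zeta w_n$ and use \eqref{eq:quad} with $G_n=\zeta z_n\cdot A(\phi_n)$. We obtain $\int\zeta w_n\cdot\Box w_n\to\int\zeta w\cdot\Box w$. Hence $\partial^aw_n\cdot\partial_aw_n\rightharpoonup\partial^aw\cdot\partial_aw$, that is, $\nu$ is trace free.

Let $P^\perp=\mathrm{Id}-P$ and $\Pi_n=(P^\perp(\phi_n)-P^\perp(u_n))/\epsilon_n$, which converges in $L^2_{loc}$ to some $\Pi$. Since $\partial\phi_n$ is tangent and $F(\phi_n)$ is normal, and likewise for $u_n$,
\[
\Pi_n\partial_bu_n+P^\perp(\phi_n)\partial_bw_n=0,\qquad \Pi_nF(u_n)+P^\perp(\phi_n)\Box w_n=\Box w_n .
\]
Therefore
\[
\Box w_n\cdot\partial_bw_n=F(u_n)\cdot\Pi_n\partial_bw_n-\Box w_n\cdot\Pi_n\partial_bu_n .
\]
The two constraints pass to the limit, so $w$ satisfies the same identity. Its right side converges as a distribution, by \eqref{eq:expand} and \eqref{eq:quad} with $G_n=\zeta\epsilon_n\Pi_n\partial_bu_n\cdot A(\phi_n)$. Thus $\partial^aT_{ab}[w_n]=\Box w_n\cdot\partial_bw_n$ converges to $\partial^aT_{ab}[w]$. As $T_{ab}[w_n]\rightharpoonup T_{ab}[w]+\nu_{ab}$, we get $\partial^a\nu_{ab}=0$.
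\end{proof}

The next lemma replaces the elliptic small energy regularity.

\begin{Lemma}\label{lem:static}
Let $I'\Subset I$ be intervals and $\Omega'\Subset\Omega$ disks or annuli. If $\sup_IE(\phi(t),\Omega)$ is small enough, there is a harmonic map $u:\Omega'\to N$ with
\[
\tn{\phi-u}_{I'\times\Omega'}\le C\|\phi_t\|_{L^2(I\times\Omega)} .
\]
\end{Lemma}

\begin{proof}
We use two elliptic facts. The difference of two harmonic maps of small energy is bounded in $C^3$, in the interior, by its $L^2$ norm. A map $U$ with $\|\nabla U\|_{C^2}$ small lies within $C\|\tau(U)\|_{C^1}$ in $C^2$ of a harmonic map, where $\tau(U)$ is the tension field; this follows by solving the Dirichlet problem in a chart.

For a cylinder $B=(t-r,t+r)\times D(x,r)$, let $\delta(B)$ be the infimum of $\tn{\phi-u}_B$ over harmonic $u$, computed after rescaling to $r=1$. It is small, since we may take $u$ constant. Local approximations can be joined by a partition of unity, projected to $N$ and corrected to a harmonic map. By the two facts, $\delta(B)\le C\max_j\delta(B_j)$ whenever $2B$ is covered by a fixed grid of cylinders $\frac12B_j$. The same applies to $I'\times\Omega'$.

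We claim that for each $\vartheta>0$, if the energy is small enough,
\begin{equation}\label{eq:absorb}
\delta(\tfrac12B)\le\vartheta\,\delta(B)+C_\vartheta r^{-1/2}\|\phi_t\|_{L^2(B)} .
\end{equation}
Otherwise there are counterexamples with $r=1$, energy tending to zero, and $\|\partial_t\phi_n\|_{L^2}=o(\epsilon_n)$, where $\epsilon_n=\delta(B)\to0$. Apply Lemma \ref{lem:lin} to almost minimizing $u_n$, which converge to a point $p$. We find $w_t=0$ and $\nu=0$. So $w_n$ converges strongly to a harmonic function $w$ with values in $T_pN$. The projection of $u_n+\epsilon_nw$ to $N$ has tension $o(\epsilon_n)$. Hence there is a harmonic $u_n'$ such that $z=\phi_n-u_n'$ is $o(\epsilon_n)$ in $H^1(\frac34B)$. Since
\[
\Box z\cdot z_t=-F(u_n')\cdot\partial_t\phi_n=O(|z||z_t|),
\]
the energy estimate gives $\tn z_{\frac12B}=o(\epsilon_n)$, a contradiction.

Let $\mathcal N$ be the supremum of $r^{1/2}\delta(B)$ over $4B\subset I\times\Omega$; it is finite. Covering $2B$ by cylinders of radius $r/100$ and using \eqref{eq:absorb}, we get $\mathcal N\le C\vartheta\mathcal N+C_\vartheta\|\phi_t\|_{L^2}$. Take $\vartheta$ small and patch once more.
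\end{proof}

Fix $\epsilon_1<E_0/4$ so that the lemma applies to $\frac12B\subset B$ when the energy is at most $\epsilon_1$.

Suppose that $\tn{\phi_n-u}\to0$ locally in some open set, with $u$ harmonic, and that $\partial_t\phi_n=O(\epsilon_n)$ in $L^2_{loc}$ with $\epsilon_n\to0$. Lemmas \ref{lem:static} and \ref{lem:lin}, applied on small cylinders, give
\[
\epsilon_n^{-1}\partial_t\phi_n\rightharpoonup\psi,\qquad \epsilon_n^{-2}|\partial_t\phi_n|^2\rightharpoonup|\psi|^2+\nu_{00},\qquad \Box\psi=F'(u)\psi,
\]
with $\nu$ as in \eqref{eq:lin}. The local tensors $\nu$ agree on overlaps, because the normalized difference of two choices of $u_n$ is compact in $C^1_{loc}$. We call $(\psi,\nu)$ a \emph{linear limit over $u$}.

\begin{Lemma}\label{lem:structure}
Let $\phi_n$ be wave maps of bounded energy on a fixed cylinder, or on domains exhausting $\R^{1+2}$, with $\partial_t\phi_n\to0$ in $L^2_{loc}$. Then, locally uniformly in $t$,
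\[
e(\phi_n(t))\rightharpoonup e(u)+\sum_im_i\delta_{x_i},
\]
where $u$ is harmonic, $m_i\ge E_0$, and $\tn{\phi_n-u}\to0$ locally away from the $x_i$.

In the entire case only the component $T_{00}$ of the stress tensor survives in the limit. If, moreover, the total limit energy is less than $2E_0$, then either $u$ is constant and there is at most one atom, or $u$ is a harmonic sphere and there is no atom.
\end{Lemma}

\begin{proof}
The limit measure is independent of $t$, since $\partial_te=\operatorname{div}(\phi_t\cdot\nabla\phi)$. It has finitely many atoms of mass at least $\epsilon_1$. Elsewhere Lemma \ref{lem:static} gives convergence to $u$, whose singularities are removable \cite{SU}.

Given an atom $x_i$, choose times $t_n$ at which the Hardy--Littlewood maximal function of the kinetic energy near $x_i$ tends to zero. Choose $r_n\to0$ so that the largest energy at time $t_n$ in a disk of radius $r_n$ near $x_i$ is $\epsilon_1/2$, and rescale about such a disk. The first paragraph applies to the rescaled maps, and their limit has no atom. It is thus a harmonic sphere, so $m_i\ge E_0$.

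The remaining assertions follow from \eqref{eq:line} and the conformality of harmonic spheres.
\end{proof}

The plan for Theorem \ref{thm:local} is as follows. We descend the neck along well chosen times, on which the radiation decays, until we meet the largest bubble in the current time window (Section 4). This bubble stays confined for a time much longer than its size. We then show that it is almost static, so that by \eqref{eq:virial} the neck speed is at most a negative power of that time (Section 5). Both steps are blow-up arguments resting on the next section. The principle that a confined non-static solution must radiate is familiar from \cite{SW,DKM}.

\section{Liouville theorems for the linearized equation}

Let $\A_r=D_{2r}\setminus D_r$. For a linear limit we put
\begin{equation}\label{eq:kappa}
\kappa(t,r)^2=r^{-1}\int_{(t-r,t+r)\times\A_r}\big(|\psi|^2dx\,dt+d\nu_{00}\big).
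\end{equation}
For a wave map, $\kappa$ is defined in the same way with $|\phi_t|^2dx\,dt$.

\begin{Lemma}\label{lem:free}
Let $(\psi,\nu)$ be a linear limit on $\R\times(\R^2\setminus\{0\})$ over a constant map. Suppose that
\[
\kappa(t,r)\le C(r^{-\gamma}+r^{-\gamma-1})(1+r+|t|)^\vartheta,\qquad 0\le\vartheta<1,\quad\gamma>\vartheta+\tfrac12 .
\]
Then $\nu=0$ and $\psi$ is independent of $t$. If $\kappa(t,r)\le Cr^{-\gamma}$ with $\gamma>\frac12$ not an integer, then also $\psi=0$.
\end{Lemma}

\begin{proof}
Let $\varrho=|x|^2-\frac12(t-t_0)^2-r_0^2$. Let $f$ be smooth and convex, with $f=0$ on $(-\infty,0]$ and $0<f'\le1$ on $(0,\infty)$. Let $\chi$ be a radial cutoff equal to $1$ on $D_1$ and supported in $D_2$. The Hessian of $f(\varrho)\chi(x/R)$ pairs to zero with $\nu^{ab}$. By \eqref{eq:lin}, $\nu^{ab}\partial_a\partial_b\varrho=\nu_{00}$, and the term containing $f''$ is nonnegative. Hence
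\[
\int f'(\varrho)\chi(x/R)\,d\nu_{00}\le C\nu_{00}\big(\{|t-t_0|\le3R\}\times\A_R\big)\le CR^{1+2\vartheta-2\gamma}\to0 .
\]
Varying $t_0$ and $r_0>0$ gives $\nu=0$. This argument does not use that $u$ is constant.

Let $\psi_\ell(t,r)$ be an angular Fourier coefficient of $\psi$. Let $H$ be either Hankel function of order $\ell$, let $\zeta\in C_c^\infty(\R\setminus\{0\})$, and put
\[
h(t,r)=\int e^{i\xi t}\zeta(\xi)H(|\xi|r)\,d\xi .
\]
Both $\psi_\ell$ and $h$ solve $\partial_t^2=\partial_r^2+r^{-1}\partial_r-\ell^2r^{-2}$. So $W=\int r(\psi_\ell\,\partial_rh-h\,\partial_r\psi_\ell)\,dt$ is independent of $r$. The asymptotic expansion of $H$ gives
\[
|h|+|\partial_rh|\le Cr^{-1/2}(1+||t|-r|)^{-10}\qquad(r\ge1).
\]
Average $W$ over $R<r<2R$ with a smooth weight, move the derivative off $\psi_\ell$, and apply the Cauchy--Schwarz inequality on time intervals of length $2R$. This yields
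\[
|W|\le C\sum_{j\in\mathbb Z}(1+|j|)^{-9}\kappa(jR,R)\to0 .
\]
The two Hankel functions have nonzero Wronskian. Therefore the time Fourier transform of $\psi_\ell$ is supported at $\xi=0$. Thus $\psi$ is a polynomial in $t$, of degree zero because $\vartheta<1$.

In the last case $\psi$ is harmonic and $|\psi|\le C|x|^{-\gamma-1}$, so each Fourier coefficient vanishes.
\end{proof}

The next proof uses a monotonicity formula of the type introduced by Kato \cite{Kato}.

\begin{Lemma}\label{lem:jacobi}
For each $m_1<2E_0$ there is $\gamma_0$ with the following property. Let $u$ be a harmonic sphere with $E(u)\le m_1$, and let $\Box\psi=F'(u)\psi$ on $\R^{1+2}$. If
\[
\sup_t\|\psi\|_{L^2((t-1,t+1)\times D(x,1))}\le C(1+|x|)^{-\gamma_0},
\]
then $\psi=0$.
\end{Lemma}

\begin{proof}
Translate and dilate $u$ so that its largest energy in a unit disk is $\epsilon_1$ and is attained on $D_1$. The normalized maps form a compact family on $\mathbb S^2$, since bubbling at infinity would require energy $2E_0$ \cite{SU}. Hence $|\nabla u|\le C_0(1+|x|)^{-2}$ with $C_0=C_0(m_1)$.

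Let $f$ be a mollification of $\psi$ in time. By elliptic regularity $f$ is smooth and $|f|+|\partial f|\le C(1+|x|)^{-\gamma_0}$. With $s=\log|x|$,
\[
|f_{ss}+f_{\theta\theta}-e^{2s}f_{tt}|\le C_1e^{-|s|}(|f|+|f_s|+|f_\theta|),\qquad C_1=C_1(m_1).
\]
For large $\tau$ put $p=\tau(2+\tanh\frac s2)$, so that $\tau\le p\le3\tau$ and $2pp'-p''\ge\frac12\tau^2e^{-|s|}$. The function $h=f\exp\int_0^sp$ satisfies
\[
h_{ss}+h_{\theta\theta}+(p^2-p')h-e^{2s}h_{tt}=2ph_s+\mathcal R,
\]
where $|\mathcal R|\le C_1e^{-|s|}(4\tau|h|+|h_s|+|h_\theta|)$. Taking norms in $L^2(e^{-|t|/L}dt\,d\theta)$, define
\[
\mathcal E(s)=\|h_s\|^2-\|h_\theta\|^2+(p^2-p')\|h\|^2+e^{2s}\|h_t\|^2 .
\]
Differentiation gives
\[
\mathcal E'\ge4p\|h_s\|^2+(2pp'-p'')\|h\|^2+2e^{2s}\|h_t\|^2-2\|h_s\|\|\mathcal R\|-2L^{-1}e^{2s}\|h_t\|\|h_s\| .
\]
For $e^s\le L$ the last term is at most $\frac12e^{2s}\|h_t\|^2+2\|h_s\|^2$ in absolute value. With $b=48C_1^2\tau^{-1}e^{-2|s|}$,
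\begin{align*}
2\|h_s\|\|\mathcal R\|&\le\tau\|h_s\|^2+b\big(\tau^2\|h\|^2+\|h_s\|^2+\|h_\theta\|^2\big)\\
&\le\tau\|h_s\|^2+b\big(10\tau^2\|h\|^2+2\|h_s\|^2+e^{2s}\|h_t\|^2-\mathcal E\big).
\end{align*}
So for $\tau=\tau(m_1)$ large, $\mathcal E'-b\,\mathcal E\ge e^{-|s|}\|h\|^2$ on $s\le\log L$. Since $b$ is integrable and $\mathcal E(-\infty)=0$,
\[
\int_{-\infty}^{\log L}e^{-|s|}\|h\|^2ds\le C|\mathcal E(\log L)|\le CL^{6\tau+3-2\gamma_0}.
\]
Take $\gamma_0=3\tau+2$ and let $L\to\infty$.
\end{proof}

We also need to know that a mild singularity on the axis does not trap energy.

\begin{Lemma}\label{lem:finite}
Let $w\in H^1_{loc}$ and $\nu$ satisfy \eqref{eq:lin} with $u$ constant on $I\times(D_1\setminus\{0\})$, and put
\[
\mu=(|w_t|^2+|x|^{-2}|w_\theta|^2)\,dx\,dt+\nu_{00}.
\]
If $\mu((t-r,t+r)\times\A_r)\le Cr^{1-2\alpha}$ for some $\alpha<1$, then $\mu$ is finite near each point of $I\times\{0\}$.
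\end{Lemma}

\begin{proof}
We shrink $I$ and the disk as needed. The hypothesis gives $\mu(I\times\A_r)\le Cr^{-2\alpha}$, so $\int|x|^2d\mu<\infty$.

Pair $\nu^{ab}$ with the Hessian of $f(|x|^2-r_0^2)\chi(x)\zeta(t)^2$, with $f$ as in Lemma \ref{lem:free} and cutoffs $\chi,\zeta$. The main term is $2\int f'\chi\zeta^2d\nu_{00}$. The mixed derivatives contribute at most $\int f'\chi\zeta^2d\nu_{00}+C\int|x|^2d\nu_{00}$. The other terms are nonnegative or bounded by $C\int|x|^2d\nu_{00}$. Letting $r_0\to0$ and $f'\to1$ on $(0,\infty)$, we see that $\nu_{00}$ is finite.

The circular mean $\bar w$ is a radial wave. Therefore
\[
\frac d{dr}\int_{|t-t_0|<a+r}r^2(|\bar w_t|^2+|\bar w_r|^2)\,dt\ge2r\int_{|t-t_0|<a+r}|\bar w_t|^2dt ,
\]
and integrating in $r$ shows that $\bar w_t\in L^2$ near the axis.

The remainder $z=w-\bar w$ satisfies $\|z\|_{L^2(I\times\A_r)}\le Cr^{1-\alpha}$. Multiplying $\Box z=0$ by $z$ and a cutoff gives $\|\partial z\|_{L^2(I\times\A_r)}\le Cr^{-\alpha}$. Since $z$ has zero circular means and $\alpha<1$, it solves $\Box z=0$ across the axis: subtract from a test function its value on the axis, and cut off at $|x|=r\to0$. The mollifications of $z$ in time are thus smooth. For them, \eqref{eq:virial} multiplied by $\zeta^2$ gives
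\[
\int\zeta^2\chi|z_t|^2\le C\int|x|^2|\partial z|^2\le C .
\]
So $z_t\in L^2$ near the axis. Multiplying the equation by $z$ once more gives $\nabla z\in L^2$.
\end{proof}

\section{Decay of the excess on the neck}

In this section and the next, $\phi=\phi_n$ is as in Theorem \ref{thm:local} and $n$ is large. By \eqref{eq:line}, $\partial_t\phi_n\to0$ in $L^2_{loc}$, so $m\ge E_0$. Fix $m_0<E_0$ and $m_1$ with $m<m_1<2m_0$. Fix also $\alpha\in[\frac34,1)$, whose value will be chosen in Section 5. After a dilation, the domain is a cylinder large enough to contain all the regions used below, and the energy at each time is at most $(m+m_1)/2$.

A \emph{frame} is a map $\F(y)=(t,x)+rB_cy$ with $\Gamma_c\le3$, and $(t,r)$ is its \emph{label}. The frames $y\mapsto\F(\rho y+(\tau,0))$ are called \emph{coaxial} with $\F$; there is one for each label. The distance from $\F$ to $\F'$ is the size of the affine map $\F^{-1}\F'-\mathrm{id}$.

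Fix a radial nonincreasing cutoff $\chi$, equal to $1$ on $D_1$ and supported in $D_2$, and an even function $0\le\zeta\in C_c^\infty(-1,1)$ with integral $1$. Let
\[
Z=\{|t|,|x|<100\},\qquad S=\{|t|<10,\ \tfrac1{10}<|x|<10\}.
\]
Using the wave map $\phi\circ\F$, we define the mass, moments, speed and excess of $\F$ by
\begin{gather*}
M=\int\zeta\chi\,e,\qquad \mathcal I=\Big(\int\zeta\chi\,x\,e,\ \int t\zeta\chi\,x\,e\Big),\\
v^2=\int\zeta\,|x\cdot\nabla\chi|\,e,\qquad d^2=\int_S|\phi_t|^2+|\phi_\theta|^2 .
\end{gather*}
A frame is \emph{admissible} if $\mathcal I=0$, $M\ge m_0$ and $\int_Z|x|^2e\le\eta$, where $\eta$ is a small constant. We shall see that a label carries at most one admissible frame $\F_{t,r}$. We write $M(t,r)$, $v(t,r)$, $d(t,r)$ for its quantities, and put $d(t,r)=1$ if there is none.

\begin{Proposition}\label{prop:neck}
There are constants $c,C,L_0>0$ and, for each $n$, a label $(t_*,r_*)$ and numbers $R_*\to\infty$, $v_*\to0$, such that $d(t_*,r_*)\ge c$ and the following hold. For $|t-t_*|\le R_*r_*/2$ and $L_0\le L\le R_*$, the frame $\F_{t,Lr_*}$ exists and
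\begin{gather}
d(t,Lr_*)+|v(t,Lr_*)-v_*|\le CL^{-\alpha},\label{eq:decay}\\
|M(t,Lr_*)-m|\le CL^{-\alpha}+Cv_*^2\log R_*+o(1).\label{eq:mass}
\end{gather}
\end{Proposition}

Two lemmas are needed for the proof. Call $(t',r')$ a \emph{neighbor} of $(t,r)$ if $|t'-t|\le r$ and $r/2\le r'\le2r$.

Consider first any frame in which the energy on $S$ is small. By Lemma \ref{lem:static}, $\tn{\phi-u}\le Cd$ on a slightly smaller region, for some harmonic $u$. The field $u_\theta$ solves the linearized equation, so $\|u_\theta\|_{C^2}\le Cd$. With $s=\log|x|$ we have $\partial_s|u_s|^2=-2u_s\cdot u_{\theta\theta}$. Hence $|u_s|$ is constant up to $O(d)$. Consequently the coaxial frames with neighboring labels have speed $v+O(d)$, and for $|t|\le4$,
\begin{equation}\label{eq:annulus}
E(\phi(t),D_5\setminus D_{1/4})\le C(v+d)^2,\qquad \int|x\cdot\nabla\chi|\,T_{rr}\,dx\ge\tfrac12v^2-Cd^2 .
\end{equation}

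\begin{Lemma}\label{lem:frames}
If $\eta$ is small, the following hold.
\begin{itemize}
\item[(a)] An admissible frame has $M\le m_1$, $\Gamma_c\le2$ and $d<1$. It is the only admissible frame with its label.
\item[(b)] Let $\F,\F'$ be admissible, the label of $\F'$ being a neighbor of that of $\F$. Then $\F'$ is within $Cd$ of the frame $\G$ coaxial with $\F$ that has the same label, and
\[
|v'-v|\le Cd,\qquad |M'-M|\le C(d+v^2).
\]
\item[(c)] Let $\G_n$ be frames with $\Gamma_c\le2$ in which $e(\phi_n)\rightharpoonup m'dt\otimes\delta_0$ near $\overline Z$, with $m'>m_0$. Then for large $n$ there are admissible frames with the same labels whose distance to $\G_n$ tends to zero. Their $d$ and $v$ tend to zero.
\end{itemize}
\end{Lemma}

\begin{proof}
Consider admissible frames with $\eta\to0$. By \eqref{eq:line}, their stress tensors converge in $Z$ to that of a point mass $M\ge m_0$ at rest on the axis. In the original coordinates this point has energy $\Gamma_cM\le(m+m_1)/2$, which gives the bounds in (a). Two such points on different lines would have energy at least $2m_0>m_1$. Hence, in (b), the distance from $\G$ to $\F'$ tends to zero with $\eta$.

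The moments of a frame near $\G$ are pairings of $T$ with smooth tensors that depend smoothly on the frame. So, as functions of the frame, they converge with all derivatives to those of the point mass. If the axis is displaced by $a$ and its velocity by $b$, the limiting moments are $-M(a,b\int t^2\zeta)$ to first order. By the inverse function theorem, exactly one frame near $\G$ with the same label has $\mathcal I=0$, and its distance to $\G$ is at most $C|\mathcal I(\G)|$. This proves the uniqueness in (a). The same argument proves (c).

To bound $\mathcal I(\G)$, work in the frame $\F$ and put $I(t)=\int\chi\,x\,e\,dx$. Then
\[
I''=\int\partial_i\partial_j(\chi x)\,T_{ij}\,dx .
\]
The weight is odd and supported in $\A_1$. Since $u_\theta=O(d)$, the differences $T_{ij}(t,x)-T_{ij}(t,-x)$ and $e(t,x)-e(t,-x)$ are $O(d)$ in $L^1(D_5\setminus D_{1/4})$. Thus $|I''|\le Cd$, and $\mathcal I(\F)=0$ gives $|I|\le Cd$ for $|t|\le4$. Replacing $\chi$ by $\chi(\cdot/\rho)$, $\frac12\le\rho\le2$, changes $I$ by $O(d)$ for the same reason. Hence $|\mathcal I(\G)|\le Cd$.

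Finally, $v(\G)=v+O(d)$ as noted above. By \eqref{eq:annulus} and energy conservation, $M(\G)=M+O((v+d)^2)$. Passing from $\G$ to $\F'$ changes $M$ by $O(d)$ and $v^2$ by $O(d(v+d)^2)$. This proves (b).
\end{proof}

Define the weighted excess
\[
\mathbf d(t_0,s)=\sup\big\{(r/s)^\alpha d(t,r):|t-t_0|\le s,\ 0<r\le s\big\}.
\]
Suppose $\mathbf d(t_0,s)\le\epsilon$. Join $(t_0,s)$ to $(t,s)$ and then to $(t,r)$ through neighbors. Lemma \ref{lem:frames} gives
\begin{equation}\label{eq:speed}
|v(t,r)-v(t_0,s)|\le C\epsilon(s/r)^\alpha\qquad\text{if }|t-t_0|\le s,\ r\le s,\ \epsilon(s/r)^\alpha<1 .
\end{equation}

\begin{Lemma}\label{lem:step}
There is $c>0$ such that, if $\mathbf d(t_0,s)\le\epsilon\le c$ and $v(t_0,s)\le c$, then one of the following holds.
\begin{itemize}
\item[(a)] $\mathbf d(t_1,s_1)\le\epsilon/2$ for some $|t_1-t_0|\le s/4$ and $cs\le s_1\le s/4$.
\item[(b)] $d(t,r)\ge c$ and $(r/s)^\alpha\ge c\epsilon$ for some $|t-t_0|\le s/2$ and $r\le s$.
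\end{itemize}
\end{Lemma}

\begin{proof}
Suppose that both fail along a sequence with $c_n\to0$. Normalize $t_0=0$, $s=1$, and write $\epsilon_n$ for $\epsilon$.

{\bf Step 1.} \emph{The linear limit.} Let $(t_n,r_n)$ be labels with $v(t_n,r_n)\to0$, and let $\epsilon_n'\to0$. Assume that
\[
d(t_n+r_nt,r_n\rho)\le\epsilon_n'\rho^{-\alpha},
\]
either eventually on each compact subset of $\R\times(0,\infty)$, or for $|t|\le1$, $\rho\le1$. Use the coordinates of $\F_{t_n,r_n}$. By Lemma \ref{lem:frames}, the admissible frames with labels in a compact set are within $O(\epsilon_n')$ of coaxial ones, and their speeds tend to zero. By \eqref{eq:annulus}, the energy tends to zero locally away from the axis. So a change of frame of size $O(\epsilon'_n)$ alters $\phi_t$ and $\phi_\theta$ there by only $o(\epsilon_n')$ in $L^2$. In particular $\phi_t,\phi_\theta=O(\epsilon_n')$ in $L^2_{loc}$.

Apply Lemmas \ref{lem:static} and \ref{lem:lin} on an annulus. As $\partial_\theta u_n=O(\epsilon_n')$, the nonradial part of $u_n/\epsilon_n'$ converges smoothly to a harmonic function, which we add to $w$. Then $w_t$ and $w_\theta$ are the weak limits of $\phi_t/\epsilon_n'$ and $\phi_\theta/\epsilon_n'$. The functions $w$ obtained on different annuli differ by $a+b\log|x|$, so they can be joined.

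We obtain $(w,\nu)$ on $\R\times(\R^2\setminus\{0\})$ in the first case, and on $(-\frac12,\frac12)\times(D_1\setminus\{0\})$ in the second. The measure $\mu$ of Lemma \ref{lem:finite} satisfies
\begin{equation}\label{eq:mu}
\mu((\tau-\rho,\tau+\rho)\times\A_\rho)\le C\rho^{1-2\alpha}.
\end{equation}
Conversely, consider labels whose coaxial frames converge to $y\mapsto\rho y+(\tau,0)$. Provided the set on the right lies in the domain of $w$,
\begin{equation}\label{eq:mu2}
\limsup\,(d/\epsilon_n')^2\le C\rho^{-1}\mu\big((\tau,0)+\rho\overline S\big).
\end{equation}

{\bf Step 2.} \emph{If $|t_n|\le\frac12$ and $r_n\to0$, then $r_n^\alpha d(t_n,r_n)=o(\epsilon_n)$.} Otherwise, put $\epsilon_n'=\epsilon_nr_n^{-\alpha}$. Then $d(t_n,r_n)\ge c'\epsilon_n'$ for a fixed $c'>0$, and in particular $r_n^\alpha\ge c'\epsilon_n$. Since (b) fails, $d(t_n,r_n)<c_n$. Hence $\epsilon_n'\to0$, and $v(t_n,r_n)\to0$ by \eqref{eq:speed}.

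We are in the first case of Step 1. By \eqref{eq:mu} and Lemma \ref{lem:free}, $w_t=0$ and $\nu=0$. Then $w_\theta$ is harmonic with $|w_\theta|\le C|x|^{-\alpha}$, so it vanishes too. Now \eqref{eq:mu2} gives $d(t_n,r_n)=o(\epsilon_n')$, a contradiction.

{\bf Step 3.} \emph{Choice of $(t_1,s_1)$.} Apply the second case of Step 1 to the label $(0,1)$. By Lemma \ref{lem:finite}, $\mu(\{|t|\le\frac14,\ 0<|x|\le10s_1\})\to0$ as $s_1\to0$. Averaging over $|\tau_1|\le\frac1{10}$, we can fix $s_1\le\frac1{100}$ and $\tau_1$ such that
\[
Q:=s_1^{-1}\mu\big(\{|t-\tau_1|\le11s_1,\ 0<|x|\le10s_1\}\big)
\]
is as small as we wish. Let $t_1$ be the original time of the point $(\tau_1,0)$.

Since (a) fails, there are labels $(t_n,r_n)$ with $|t_n-t_1|\le s_1$, $r_n\le s_1$ and $(r_n/s_1)^\alpha d(t_n,r_n)>\epsilon_n/2$. By Step 2 we may assume $r_n\to\rho>0$. Then \eqref{eq:mu2} gives
\[
\tfrac14\le C(\rho/s_1)^{2\alpha-1}Q\le CQ,
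\]
which is false for small $Q$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:neck}.}
By Lemma \ref{lem:frames}(c), $d(t,r)\to0$ locally uniformly for $r>0$. Also $v(0,1)\to0$ and $M(0,1)\to m$. Since $d\le1$, it follows that $\epsilon:=\mathbf d(0,1)\to0$.

Starting from $(t_0,s_0)=(0,1)$, apply Lemma \ref{lem:step} as long as (a) holds. This gives labels with $\mathbf d(t_i,s_i)\le2^{-i}\epsilon$. By \eqref{eq:speed} the speed changes by at most $C2^{-i}\epsilon$ in the $i$th step, so the lemma remains applicable. The process stops, because a smooth map has no admissible frames of arbitrarily small radius.

Suppose it stops at $(t_j,s_j)$. Let $(t_*,r_*)$ be the label given by (b), and put $R_*=s_j/r_*$ and $v_*=v(t_j,s_j)$. Then $v_*\to0$ and
\[
c\,2^{-j}\epsilon\le R_*^{-\alpha}\le c^{-1}2^{-j}\epsilon .
\]
Hence $R_*\to\infty$ and $j\le C\log R_*$, and \eqref{eq:decay} follows from \eqref{eq:speed}.

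By Lemma \ref{lem:frames}(b), the mass changes by at most $C(2^{-i}\epsilon+v_*^2)$ in the $i$th step. Below $s_j$, it changes by at most $C(L^{-\alpha}+v_*^2)$ between neighbors at scale $Lr_*$. Summation gives \eqref{eq:mass}. \qed

\section{A confined bubble is almost static}

We keep the notation of Proposition \ref{prop:neck}. The purpose of this section is to prove the following.

\begin{Proposition}\label{prop:core}
If $\alpha$ is close enough to $1$, there is $K$ such that $v_*\le R_*^{-1/K}$ for large $n$. Moreover, there is a harmonic sphere $\omega$ with
\[
\lim_{L\to\infty}\ \limsup_{n\to\infty}|M(t_*,Lr_*)-E(\omega)|=0 .
\]
\end{Proposition}

We first show that confinement improves the decay of $\phi_t$ away from the bubble. The reason is that a multipole of $\phi_t$ which does not radiate is constant in time, and so would make $\phi$ drift too far. The three-circle argument used for this is of the kind found in \cite{QT}.

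\begin{Lemma}\label{lem:improve}
Let $R_n\to\infty$ and $\gamma\ge\frac34$. Let $\phi_n$ be wave maps such that, uniformly for $|t|\le R_n$ and $1\le r\le R_n$,
\[
E(\phi_n(t),\A_r)\to0,\qquad \kappa_n(t,r)\le Cr^{-\gamma}.
\]
Then $\kappa_n(t,r)\le C'r^{-\gamma-1/8}$ for $|t|\le R_n^{1/2}$ and $1\le r\le R_n^{1/2}$, with $C'$ independent of $n$.
\end{Lemma}

\begin{proof}
Put
\[
\Phi(t,r)=r^{-\gamma}\Big(r^{-1/8}+\Big(\frac{r+|t|}{R_n}\Big)^{1/8}\Big).
\]
It suffices to show that $\max\kappa_n/\Phi$, taken over $|t|\le R_n$ and $1\le r\le R_n$, is bounded. Suppose that it tends to infinity and is attained at $(t_n,r_n)$, and let $\epsilon_n=\kappa_n(t_n,r_n)$. The hypothesis forces $r_n\to\infty$, $(r_n+|t_n|)/R_n\to0$ and $\epsilon_n\to0$. Rescaling by $r_n$ about $(t_n,0)$ gives a nonzero linear limit over a constant, with
\[
\kappa(t,\rho)\le C\rho^{-\gamma-1/8}+C\rho^{-\gamma}(1+\rho+|t|)^{1/8}.
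\]
By Lemma \ref{lem:free}, $\nu=0$ and $\psi=\psi(x)$. Hence $\|\psi\|_{L^2(\A_1)}>0$.

Fix a noninteger $\sigma\in(\gamma+\frac18,\gamma+\frac14)$. For $L\ge1$ put $H_n=Lr_n$ and
\begin{gather*}
f_n=\phi_n(t_n+H_n)-\phi_n(t_n),\qquad \Omega_n(\rho)=\rho^{\sigma-1}\|f_n\|_{L^2(\A_\rho)},\\
b_n=1+\sup\{\rho^\sigma\kappa_n(t,\rho):1\le\rho\le2H_n,\ |t-t_n|\le2H_n\}.
\end{gather*}
We claim that there is $C_1$, independent of $L$, such that for $n$ large depending on $L$,
\begin{equation}\label{eq:three}
\max_{1\le\rho\le H_n}\Omega_n(\rho)\le C_1b_n .
\end{equation}
Otherwise $\max\Omega_n/b_n\to\infty$ along a diagonal sequence; let $\rho_n$ attain the maximum. We have $\Omega_n(\rho)\le C\rho^\sigma$ since $N$ is bounded, and $\Omega_n(\rho)\le C(H_n/\rho)b_n$ by integrating $\partial_t\phi_n$. Hence $\rho_n\to\infty$ and $\rho_n/H_n\to0$.

Rescale by $\rho_n$ and put $a_n=\rho_n^{-\sigma}\Omega_n(\rho_n)$. By Lemma \ref{lem:static}, on each fixed annulus the two slices defining $f_n$ are within $o(a_n)$ of harmonic maps whose gradients tend to zero. The difference $h_n$ of these maps satisfies $|\Delta h_n|\le o(1)(|h_n|+|\nabla h_n|)$. So $f_n/a_n$ converges in $L^2_{loc}$ to a nonzero harmonic function on $\R^2\setminus\{0\}$ bounded by $C|x|^{-\sigma}$. This is impossible for noninteger $\sigma$, and \eqref{eq:three} follows.

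The function $\rho^\sigma\Phi(t,\rho)$ increases with $\rho$, and $1\le r_n^\sigma\Phi(t_n,r_n)=o(\epsilon_nr_n^\sigma)$. Therefore
\[
b_n\le C\epsilon_nr_n^\sigma L^{\sigma-\gamma+1/8}\le C\epsilon_nr_n^\sigma L^{3/8}.
\]
After rescaling by $r_n$, $f_n/\epsilon_n\rightharpoonup L\psi$. So \eqref{eq:three} at $\rho=r_n$ gives $L\|\psi\|_{L^2(\A_1)}\le CL^{3/8}$ for every $L$, a contradiction.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:core}.}
The parameters are chosen in the following order. Fix a noninteger $\gamma>\max(36,\gamma_0+1)$, with $\gamma_0$ from Lemma \ref{lem:jacobi}. Fix an integer $J\ge8(\gamma+1)$ and put $K=21\cdot2^{J+1}$. Then choose $\alpha\in[\frac34,1)$ with $2K(1-\alpha)(\gamma+2)\le1$. Put
\[
\delta=\max(v_*,R_*^{-1/K})\to0,\qquad R=\tfrac1{10}\delta^{-K},\qquad \lambda=R^{-2(1-\alpha)} .
\]
Thus $R\le R_*/10$, $\lambda\to0$ and $\lambda^{\gamma+2}\ge\delta$.

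{\bf Step 1.} \emph{A fixed frame.} Use the coordinates of $\F_{t_*,Rr_*}$, dilated so that the length $r_*$ becomes $\lambda$. By \eqref{eq:decay} and Lemma \ref{lem:frames}(b), a step between neighbors at scale $Lr_*$ moves the center by $O(L^{1-\alpha}\lambda)$ and the velocity by $O(L^{-\alpha})$. So for $|t-t_*|\le3Rr_*$ and $L_0\le L\le R$, the frame $\F_{t,Lr_*}$ has velocity $O(L^{-\alpha})$ in the new coordinates. Its center is within $CR^{1-\alpha}\lambda=C\lambda^{1/2}$ of the axis.

Note that $R\lambda\ge R^{1/2}$. It follows that the coaxial frames at time $|t|\le R^{1/2}$ and radius $1\le r\le R^{1/2}$ satisfy
\begin{equation}\label{eq:fixed}
d+|v-v_*|\le C\lambda^{1/2}r^{-\alpha}.
\end{equation}
By \eqref{eq:annulus}, the energy on the annuli $\A_r$ tends to zero uniformly. Hence the bounds $m_0\le M\le m_1$ give, at each such time,
\begin{equation}\label{eq:total}
E(\phi(t),D_4)\ge m_0-o(1),\qquad E(\phi(t),D_{R^{1/2}})\le m_1+o(1).
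\end{equation}

Apply Lemma \ref{lem:improve} $J$ times, starting from the exponent $\frac34$, and then Lemma \ref{lem:static}. With $R_1=\delta^{-20}$ we obtain
\begin{equation}\label{eq:fast}
\|\phi_t(t)\|_{L^2(\A_r)}\le Cr^{-\gamma-1}\qquad\text{for }|t|\le10R_1,\ 4\le r\le10R_1 .
\end{equation}

{\bf Step 2.} \emph{The kinetic energy is uniformly small.} Let
\[
\mathcal K(t)=\int\chi(x/R_1)|\phi_t|^2dx,\qquad V(t)=\int\chi(x/R_1)\,\phi_t\cdot(x\cdot\nabla\phi)\,dx .
\]
By \eqref{eq:virial}, \eqref{eq:annulus} and \eqref{eq:fixed}, $V'=-\mathcal K+O(\delta^2)$. By \eqref{eq:fast}, the integral of $\chi(x/R_1)|x|^4|\phi_t|^2$ is bounded. Two applications of the Cauchy--Schwarz inequality then give $|V|\le C\mathcal K^{1/4}$.

Let $\xi$ be a cutoff equal to $1$ on $[-1,1]$. For $|t_0|\le5R_1$ put $Y=\int\xi(\delta(t-t_0))^4\mathcal K\,dt$. Integration by parts and H\"older's inequality give $Y\le C\delta+C\delta^{1/4}Y^{1/4}$. Thus
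\[
\int_{|t-t_0|<1/\delta}\mathcal K\,dt\le C\delta^{1/3}.
\]
Consequently, rescale $\phi$ by any factor $r\in[\delta^{1/4},\delta^{-10}]$ about any point with $|t|\le R_1$ and $|x|\le\delta^{-10}$. The rescaled maps satisfy $\phi_t\to0$ in $L^2_{loc}$. By \eqref{eq:total}, they fall under the last alternative of Lemma \ref{lem:structure}.

{\bf Step 3.} \emph{Decay on cylinders of small energy.} Call $B=(t-r,t+r)\times D(x,r)$ \emph{regular} if $|t|,|x|,r\le R_1$ and $E(\phi(t),D(x,4r))\le\epsilon_1$. Put $\kappa(B)=r^{-1/2}\|\phi_t\|_{L^2(B)}$. We claim that for large $n$,
\begin{equation}\label{eq:claim}
(1-|t|/R_1)\,r^\gamma\kappa(B)\le\delta^9\qquad\text{for all regular }B .
\end{equation}
By \eqref{eq:total}, a regular cylinder has $4r\le|x|+4$. Together with \eqref{eq:fast}, this gives $r^\gamma\kappa(B)\le C/(1+|x|)$. Also $\kappa(B)\le C$.

If \eqref{eq:claim} fails, choose $B_n$ at which the left side exceeds $\delta^9$ and is at least half of its supremum. The preceding bounds give
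\[
|x_n|,r_n\le C\delta^{-9},\qquad r_n\ge c\delta^{9/\gamma}\ge\delta^{1/4},\qquad R_1-|t_n|\ge c\delta^{-11}\gg r_n .
\]
Rescale $B_n$ to the unit cylinder. By Step 2, $\epsilon_n:=\kappa(B_n)\to0$, and Lemma \ref{lem:structure} gives a limit $u$. Every fixed cylinder of radius $\rho$ that is regular for large $n$ has $\kappa\le3\epsilon_n\rho^{-\gamma}$. So we obtain a linear limit $(\psi,\nu)$ away from the possible atom. The atom lies outside $D_4$, since $B_n$ is regular. Hence $(\psi,\nu)\ne0$.

{\bf Case 1.} \emph{$u$ is constant.} Let $x_1$ be the atom, or any point outside $D_4$ if there is none. Cylinders of radius $|x-x_1|/8$ about $x$ are eventually regular. Hence $\kappa(t,\rho)\le C\rho^{-\gamma}$ on the annuli about $x_1$, and Lemma \ref{lem:free} gives $(\psi,\nu)=0$ away from $x_1$.

{\bf Case 2.} \emph{$u$ is a harmonic sphere.} There is no atom, and cylinders of radius $c'(1+|x|)$ are eventually regular for a small $c'$. The first part of the proof of Lemma \ref{lem:free}, used with two different axes, gives $\nu=0$. The $L^2$ norm of $\psi$ on a unit cylinder about $x$ is at most $C(1+|x|)^{1/2-\gamma}$. So $\psi=0$ by Lemma \ref{lem:jacobi}.

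Both cases are contradictory, which proves \eqref{eq:claim}.

{\bf Step 4.} \emph{The bubble.} Let $(\tau_n,y_n)=O(\lambda^{1/2})$ be the origin of $\F_{t_*,L_0r_*}$. Rescale by $\lambda\ge\delta^{1/4}$ about this point. By Step 2 we get a limit, and it has positive energy because $M\ge m_0$. If it were an atom, Lemma \ref{lem:frames}(c) would give $d(t_*,r_*)\to0$, contrary to Proposition \ref{prop:neck}. It is therefore a harmonic sphere $\omega$, and the convergence is strong.

In the rescaled coordinates, $\F_{t_*,Lr_*}$ has radius $L$, center $O(L^{1-\alpha})$ and velocity $O(L^{-\alpha})$. Letting $n\to\infty$ and then $L\to\infty$ proves the second assertion of the proposition.

{\bf Step 5.} \emph{The speed.} No rescaling by $\lambda$ at time $\tau_n$ about points of $D_{\delta^{-3}}$ has an atom. Indeed, together with $\omega$ it would carry energy $2E_0$, contrary to \eqref{eq:total}. Hence, for some $c'>0$, all cylinders of radius $c'\lambda$ at time $\tau_n$ with centers in $D_{\delta^{-3}}$ are regular.

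Put $\rho=\delta^{-2}$ and cover $D_{2\rho}$ by $C(\rho/\lambda)^2$ of them. By \eqref{eq:claim},
\[
\frac1\lambda\int_{|t-\tau_n|<c'\lambda}\int_{D_{2\rho}}|\phi_t|^2\le C\rho^2\lambda^{-2\gamma-2}\delta^{18}\le C\delta^{12}.
\]
Now average \eqref{eq:virial}, with the cutoff $\chi(x/\rho)$, against a smooth weight on this time interval. Using \eqref{eq:annulus} and \eqref{eq:fixed}, we find
\[
v_*^2\le C\rho^{-2\alpha}+C\delta^{12}+C\lambda^{-1}\rho\,\delta^6\le C\delta^3 .
\]
Thus $v_*<\delta$ for large $n$. By the definition of $\delta$, this means that $v_*\le R_*^{-1/K}$. \qed

\begin{Remark}
The bound $m<2E_0$ ensures that each blow-up limit has at most one singular line. With two such lines, the defect measure $\nu$ could be carried by the rays that join them, and Lemma \ref{lem:free} does not rule this out. This is one reason why our argument stops at a single bubble.
\end{Remark}

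\section{Proof of Theorem \ref{thm:main}}

\noindent{\bf Proof of Theorem \ref{thm:local}.}
By Proposition \ref{prop:core}, $v_*^2\log R_*\to0$. Letting $n\to\infty$ and then $L\to\infty$ in \eqref{eq:mass} gives $m=E(\omega)$. \qed
\medskip

The bubble found in this proof lives at a time chosen by the argument. To return to the prescribed times $t_n$, we use the following consequence of Sard's theorem.

\begin{Lemma}\label{lem:sard}
The set $\Sigma$ has Lebesgue measure zero.
\end{Lemma}

\begin{proof}
By the Lyapunov--Schmidt reduction \cite[Chapter 3]{Simon}, the harmonic maps $\mathbb S^2\to N$ in a $C^3$ neighborhood of a given one correspond to critical points of a smooth function on a finite dimensional ball. Their energies are the critical values, which form a null set. Countably many neighborhoods cover all harmonic maps.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
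{\bf Step 1.} \emph{Choice of times.} For $0<\epsilon<1$ and $s>0$ put
\[
\varrho=\sqrt{(t+\epsilon s)^2-|x|^2},\qquad X_\epsilon=\varrho^{-1}\big((t+\epsilon s)\partial_t+x\cdot\nabla\big).
\]
The multiplier identity of \cite[Section 3]{ST2} gives
\[
\int_{\epsilon s}^s\int_{D_t}\varrho^{-1}|X_\epsilon\phi|^2\le C+C\epsilon^{-1/2}\big(E(\phi(s),D_s)-E(\phi(\epsilon s),D_{\epsilon s})\big).
\]
The energy in the cone is monotone and bounded. So for fixed $\epsilon$ the last term tends to zero as $s\to0$, respectively $s\to\infty$. Since $\varrho\le2t$ and $|X\phi|\le t^{-1}\varrho|X_\epsilon\phi|+t^{-1}\epsilon s|\phi_t|$, we get for such $s$
\[
\int_{\epsilon s}^s\int_{D_t}|X\phi|^2\,dx\,\frac{dt}t\le C ,
\]
with $C$ independent of $\epsilon$. Letting $\epsilon\to0$, we find intervals $[s_n,8s_n]$ on which the mean of $\int_{D_t}|X\phi|^2$ tends to zero. The maximal inequality yields $t_n\in[2s_n,4s_n]$ satisfying \eqref{eq:good}.

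{\bf Step 2.} \emph{The limit measure.} Let $t_n$ satisfy \eqref{eq:good} and put $\phi_n(t,x)=\phi(t_nt,t_nx)$. We use two results of \cite{ST2}. First, wave maps of small energy with $X\phi_n\to0$ in $L^2$, for a smooth timelike field $X$, subconverge strongly in $H^1_{loc}$ to a wave map annihilated by $X$ (Section 5 there). Second, a smooth self-similar wave map of finite energy in the open cone is constant (Sections 3 and 4 there).

By the first result, $\phi_n$ converges strongly near $t=1$, away from finitely many points of $D_1$, to a map $U(x/t)$. The map $U$ is weakly harmonic for the Klein metric on $D_1$ and has finite Euclidean energy. It is smooth by \cite{Helein,SU}, hence constant by the second result. By the local energy inequality, the limit of $e(\phi_n(1))\,dx$ in $D_1$ is a finite sum of atoms.

{\bf Step 3.} \emph{A bubble.} Let $\Gamma_cm\,\delta_c$ be one of the atoms. Consider any rescaling $\phi_n(1+r_nt,x_n+r_nx)$ with $x_n\to c$ and $r_n\to0$. By \eqref{eq:good}, its derivative along $\partial_t+c\cdot\nabla$ tends to zero in $L^2_{loc}$. So Lemma \ref{lem:structure} applies after the boost $B_c$. As only $T_{00}$ survives in the rest frame, the limit energy on the slice $t=0$ is $\Gamma_c$ times the rest energy. Thus the rest energy is at most $m$.

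Choose $D(x_n,r_n)$ to have energy $\epsilon_1$ at time $1$, and the largest energy among the disks of that radius near $c$. The limit is then nontrivial and has no atom, so it is $\omega_c$ for a harmonic sphere $\omega$. Hence $m\ge E(\omega)\ge E_0$. On the slice $t=0$ the derivatives converge weakly, because \eqref{eq:wm} makes them weakly equicontinuous in $t$. The energy densities converge as well, so the derivatives converge strongly in $L^2_{loc}$.

{\bf Step 4.} \emph{The energy identity.} Suppose that $E(\omega)<m<2E_0$. Given $m'\in(E(\omega),m)$, choose $\rho_n$ such that
\[
E(\phi_n(1),D(x_n,\rho_n))=\Gamma_cm' .
\]
Then $r_n\ll\rho_n\ll1$. The limit of the rescaling by $\rho_n$ has an atom at the origin, and its rest energy is less than $2E_0$. By Lemma \ref{lem:structure}, it consists of that atom alone, whose rest mass is therefore $m'$. Theorem \ref{thm:local} gives $m'\in\Sigma$.

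Thus $\Sigma$ contains an interval, contrary to Lemma \ref{lem:sard}. We conclude that $m=E(\omega)$. The bubble therefore exhausts the energy near $c$, and the local strong convergence of Step 3 gives assertion 3. \qed

\end{document}
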